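\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,tcolorbox,hyperref}
\hypersetup{colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{introthm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\chr}{\operatorname{char}}
\newcommand{\fm}{\mathfrak m}

\title{Rigid ideals on complete intersection curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Huneke and Wiegand conjectured in 1994 that, over a one-dimensional
Gorenstein local domain, the tensor product of a nonfree torsion-free
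module with its dual has torsion. They proved this for hypersurfaces.
Gorenstein counterexamples were found in 2026, and the case of complete
intersections was left open. In this paper we show that the conjecture
fails for complete intersections too. Over every field we construct a
complete local domain, defined by five equations in six variables, with
a non-principal ideal $I$ such that $\Ext^1(I,I)=0$ and $I\otimes I^*$
is torsion-free. Examples in every codimension at least five follow.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:introduction}

Let $R$ be a Noetherian local domain of dimension one. For a finitely
generated $R$-module $M$, put $M^*=\Hom_R(M,R)$.

\begin{definition}
The module $M$ is \emph{rigid} if $\Ext^1_R(M,M)=0$.
\end{definition}

The Huneke--Wiegand conjecture \cite[p.~473]{HW94} asserts that if $R$
is Gorenstein and both $M$ and $M\otimes_RM^*$ are torsion-free, then
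$M$ is free. For an ideal $I$ of such a ring, $I\otimes_RI^*$ is
torsion-free exactly when $I$ is rigid \cite[Proposition~4.3]{HIW19}.

\begin{tcolorbox}
\textbf{Question.} Suppose that $R$ is a complete intersection.
\begin{enumerate}
\item[(i)] Does the Huneke--Wiegand conjecture hold over $R$?
\item[(ii)] Is it at least true that every rigid ideal of $R$ is
principal?
\end{enumerate}
\end{tcolorbox}

\subsection*{Gorenstein rings}
For general Gorenstein rings the conjecture was disproved in 2026.
Pham found a rigid two-generated monomial ideal in a symmetric
numerical semigroup ring \cite{Pha26}. At about the same time,
Christensen, Gerko and Iyengar gave a rigid two-generated ideal in a
standard graded Gorenstein domain over $\mathbb Q$, of embedding
dimension twelve \cite[\S3]{CGI26}. Neither ring is a complete
intersection.

\subsection*{Complete intersections}
To our knowledge, all previous results on the Question are
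affirmative. Huneke and Wiegand settled the case of hypersurfaces
\cite[Theorem~3.1]{HW94}, and Celikbas that of modules with bounded
Betti numbers \cite{Cel11}. Garc\'ia-S\'anchez and Leamer treated
two-generated monomial ideals in complete intersection numerical
semigroup rings \cite[Corollary~22]{GL13}. Thus no example of Pham's
kind is a complete intersection; further restrictions on such examples
are obtained in \cite{GJO26}.

The closest earlier work is \cite[\S5]{CGI26}. It answers (ii)
affirmatively for equicharacteristic rings of embedding dimension at
most three, and it ends by recording the complete intersection case as
an open question.

\subsection*{Results}
Both parts of the Question have a negative answer, in every
characteristic.

\begin{introthm}\label{thm:intro-main}
Let $k$ be any field. There are polynomials $f_1,\dots,f_5$ and an
integer $m>0$ such that
\[
 R=k[[x_0,x_1,x_2,y_0,y_1,y_2]]/(f_1,\dots,f_5)
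\]
is a one-dimensional complete intersection domain in which the ideal
$I=(x_0,y_0)^m$ is rigid and needs $m+1$ generators. In particular,
$I\otimes_RI^*$ is torsion-free and $I$ is not free.
\end{introthm}

The equations are written in \eqref{eq:equations}. If $\chr k\ne2$,
then $m=57$ and $R$ has multiplicity $5913$. The normalization of $R$
has residue field $k$, so for $k=\mathbb C$ the example is a curve
singularity with a single branch.

\begin{introthm}\label{thm:intro-all}
Let $k$ be any field, $s\ge5$ and $r\ge1$. There is a complete local
complete intersection domain of codimension $s$ and dimension $r$,
with coefficient field $k$, having a non-principal rigid ideal $I$ for
which $I$ and $I\otimes I^*$ are maximal Cohen--Macaulay.
\end{introthm}

These statements are proved in Section~\ref{sec:counterexamples}, as
Theorems~\ref{thm:main} and~\ref{thm:all}. No computer calculation is
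involved. We do not decide the Question in embedding dimensions four
and five. The next section describes the plan of the argument.

\section{Strategy of the proof}\label{sec:strategy}

We first produce a rigid ideal on a graded curve which need not be a
complete intersection, and then approximate that curve by a complete
intersection. Write $x=(x_0,x_1,x_2)$ and $y=(y_0,y_1,y_2)$. The cross
product $x\times y$ vanishes on the cone over the Segre threefold
$\mathbb P^1\times\mathbb P^2$, where we use the coordinates
\begin{equation}\label{eq:coordinates}
 t=x_0,\qquad \phi=y_0/x_0,\qquad \xi_1=x_1/x_0,\qquad \xi_2=x_2/x_0 .
\end{equation}
Two forms $g_1,g_2$ of degree $c$ define a scheme
$X\subset\mathbb P^2$ of length $c^2$. A polynomial $F$ of degree
$n<c^2$ in $\phi$ then defines a finite subscheme
$\operatorname{Spec}\Lambda$ of $\mathbb P^1\times X$. The graded curve
is the cone over this subscheme. On it, the rigidity of a suitable
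power of $(x_0,y_0)$ comes down to linear algebra in $\Lambda$
(Proposition~\ref{prop:graded}).

The next step is that rigidity depends only on a bounded jet of the
curve (Proposition~\ref{prop:criterion}). Let $R$ be a one-dimensional
local domain whose maximal ideal is generated by $x,y$, and let $B$ be
a finite birational extension containing the functions
\eqref{eq:coordinates}. The same power of $(x_0,y_0)$ is rigid in $R$
under the following two hypotheses.
\begin{enumerate}
\item[(F)] \emph{Fibre.} There is a $k$-algebra isomorphism
$B/tB\simeq\Lambda$ respecting $\phi,\xi_1,\xi_2$.
\item[(C)] \emph{Contact.} For $\nu=1,2$, the elements
$y_\nu-\phi x_\nu$ and $g_\nu(x)$ lie in $t^{2c}B$.
\end{enumerate}

We then have to achieve (F) and (C) with only five equations. This is
done in two stages.

\medskip\noindent
\emph{The equations} (Section~\ref{sec:equations}). We replace
$x\times y=0$ by $x\times y=\mathbf h$, with $\mathbf h$ of high order.
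These three equations imply $x\cdot\mathbf h=y\cdot\mathbf h=0$. So
they keep the curve close to the Segre cone, and they also cut one
dimension out of it. The other two equations are perturbations of
$g_1(x)$ and $g_2(y)$. We choose $\mathbf h$ so that, to leading order
and given those two equations, $x\cdot\mathbf h=0$ becomes $F=0$.

\medskip\noindent
\emph{The branches} (Section~\ref{sec:branches}). An estimate on
valuations shows that every branch of the resulting scheme has the
required contact (Lemma~\ref{lem:estimate}). In particular the scheme
is a curve, hence a complete intersection. We compute $B$ by
generators and relations, and a ramification index shows that it is a
domain (Proposition~\ref{prop:fibre}).

\begin{remark}[Comparison with \cite{CGI26}]
The ring of \cite[\S3]{CGI26} is generated inside $L[t]$ by $Vt$ and
$\alpha Vt$, where $L$ is a finite field extension, $V\subset L$ is a
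subspace and $\alpha\in L$. Its rigid ideal is $(t,\alpha t)$. Our
graded model has the same shape, with $\Lambda$,
$\langle1,\xi_1,\xi_2\rangle$ and $\phi$ in place of $L$, $V$ and
$\alpha$. We use a high power of the two-generated ideal. This lets the
multiplicity be large compared with the order of contact in (C), which
leaves room for the approximation. Two further ideas are classical.
Perturbing an improper intersection to obtain an extra equation on it
is the dynamic form of excess intersection \cite[Chapter~11]{Ful98},
and Lemma~\ref{lem:colon} rests on a monomial case of
Cayley--Bacharach duality. What we need of both is proved directly.
\end{remark}

\section{Setup and the graded model}\label{sec:model}

\textbf{Conventions and notation.} The field $k$ is arbitrary. Fix
integers $q,c,d$ according to the table below, and put
\[
 n=q(2c+d)-1,\qquad m=n-2c+2,\qquad e=nc^2 .
\]
\[
\begin{array}{c|ccc|ccc}
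 & q&c&d&n&m&e\\ \hline
 \chr k\ne2 & 2&9&19&73&57&5913\\
 \chr k=2 & 3&16&51&248&218&63488
\end{array}
\]
In both cases $q\ge2$ is invertible in $k$, $c\ge3$, and
\begin{equation}\label{eq:numerical}
 qc\le d,\qquad n<c^2,\qquad d-c<c^2,\qquad \gcd(d-c,e)=1 .
\end{equation}
For a triple $z=(z_0,z_1,z_2)$ set
\[
 g_1(z)=z_1^c-z_0^{c-1}z_2,\qquad g_2(z)=z_2^c .
\]
The subscheme of $\mathbb P^2$ defined by these forms has coordinate
ring
\[
 A=k[\xi_1,\xi_2]/(\xi_1^c-\xi_2,\ \xi_2^c)=k[\xi_1]/(\xi_1^{c^2}).
\]
We also write $\xi_0=1$. The monomials
$\xi_1^a\xi_2^b=\xi_1^{a+cb}$ with $0\le a,b<c$ form a basis of $A$.
For $i\in\mathbb Z$, let $A_i$ be the span of those with $a+b\le i$.
Thus $A_i=0$ for $i<0$ and $A_i=A$ for $i\ge2c-2$, while $A_{2c-3}$ is
spanned by all basis monomials except $\xi_1^{c^2-1}$.

Let $V_l\subset k[\phi]$ be the space of polynomials of degree at most
$l$. Define
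\begin{equation}\label{eq:F}
 F=(1+\phi)^n+\sum_{i=0}^{n-1}\xi_1^{i+1}\phi^i\in A[\phi],
 \qquad \Lambda=A[\phi]/(F).
\end{equation}
The algebra $\Lambda$ is local, with maximal ideal $(\xi_1,1+\phi)$,
so $\phi$ is a unit in it. As $F$ is monic of degree $n$,
multiplication identifies $V_{n-1}\otimes_kA$ with $\Lambda$, and
$\dim_k\Lambda=e$. The graded pieces of our model are the subspaces
\[
 N_i=V_{m+i}A_i\subset\Lambda\qquad(i\in\mathbb Z),
\]
where a product of subspaces means the span of the products of their
elements. We have $N_i=0$ for $i<0$ and $N_i=\Lambda$ for $i\ge2c-2$.
In between, $m+i\le n-1$, and so $N_i=V_{m+i}\otimes_kA_i$.

\begin{lemma}[Division by linear forms]\label{lem:colon}
Let $i\le2c-3$ and $\lambda\in\Lambda$. If $\xi_\nu\lambda\in N_{i+1}$
for $\nu=0,1,2$, then $\lambda\in V_{m+i+1}A_i$.
\end{lemma}
\begin{proof}
\emph{The case $i\le2c-4$.}
Write $\lambda=\sum_{l<n}\alpha_l\phi^l$ with $\alpha_l\in A$. Since
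$m+i+1\le n-1$, the hypothesis says that $\alpha_l=0$ for $l>m+i+1$,
and that $\alpha_l$, $\xi_1\alpha_l$ and $\xi_2\alpha_l$ lie in
$A_{i+1}$ for all $l$.

Suppose that a basis monomial $\xi_1^a\xi_2^b$ with $a+b=i+1$ occurs
in $\alpha_l$. As $a+b\le2c-3$, one of $a,b$ is less than $c-1$.
Multiplying by the corresponding $\xi_\nu$ gives a basis monomial
whose exponents add up to $i+2$. This monomial occurs in
$\xi_\nu\alpha_l$, because multiplication by $\xi_\nu$ shifts the
exponents of $\xi_1$ and so causes no cancellation. That contradicts
$\xi_\nu\alpha_l\in A_{i+1}$. Hence every $\alpha_l$ lies in $A_i$.

\emph{The case $i=2c-3$.}
Here $m+i+1=n$, and we show that $V_nA_{2c-3}=\Lambda$. It is enough
to treat the elements $\xi_1^{c^2-1}\phi^l$ with $0\le l<n$. By
\eqref{eq:numerical} we have $l\le c^2-2$, and in $\Lambda$
\[
 0=\xi_1^{c^2-2-l}F
 =\xi_1^{c^2-1}\phi^l+\xi_1^{c^2-2-l}(1+\phi)^n
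  +\sum_{j=0}^{l-1}\xi_1^{c^2-1-l+j}\phi^j .
\]
All terms on the right after the first lie in $V_nA_{2c-3}$.
\end{proof}

\begin{proposition}[Rigidity of the graded model]\label{prop:graded}
Let $i\le2c-3$, and let $\zeta_0,\dots,\zeta_m\in\Lambda$ satisfy
\[
 \xi_\nu(\zeta_{l+1}-\phi\zeta_l)\in N_{i+1}
 \qquad(0\le l<m,\ \ 0\le\nu\le2).
\]
Then there is $\zeta\in\Lambda$ with $\zeta_l-\phi^l\zeta\in N_i$ for
$0\le l\le m$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:colon}, each $\zeta_{l+1}-\phi\zeta_l$ belongs to
$V_{m+i+1}A_i$. If $i<0$ this space is zero, and $\zeta=\zeta_0$
works. If $i\ge0$, consider the linear map
\[
 \partial:V_{m+i}^{\oplus(m+1)}\longrightarrow V_{m+i+1}^{\oplus m},
 \qquad (w_l)_l\longmapsto(w_{l+1}-\phi w_l)_l .
\]
Its kernel consists of the tuples $(\phi^lw)_l$ with $w\in V_i$. Its
rank is therefore
\[
 (m+1)(m+i+1)-(i+1)=m(m+i+2),
\]
so $\partial$ is surjective. Tensoring with $A_i$ and mapping to
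$\Lambda$, we obtain $\omega_0,\dots,\omega_m\in N_i$ with
$\omega_{l+1}-\phi\omega_l=\zeta_{l+1}-\phi\zeta_l$. Then
$\zeta_l-\omega_l=\phi^l(\zeta_0-\omega_0)$ for all $l$, and we take
$\zeta=\zeta_0-\omega_0$.
\end{proof}

\section{Passage to nearby curves}\label{sec:criterion}

In this section $(R,\fm)$ is a one-dimensional Noetherian local domain
with coefficient field $k$ and fraction field $K$. We assume that $\fm$
is generated by $x_0,x_1,x_2,y_0,y_1,y_2$ with $x_0\ne0$, and define
$t,\phi,\xi_1,\xi_2\in K$ by \eqref{eq:coordinates}. We are also given
a ring $R\subset B\subset K$, finite over $R$, which contains these
elements and satisfies (F) and (C). The letters $\phi,\xi_\nu$ denote
both elements of $B$ and their classes in $\Lambda$.

Note that $\fm B=tB$. For $i\in\mathbb Z$, let
\[
 \ini_i:t^iB\longrightarrow\Lambda,\qquad t^ib\longmapsto b\bmod tB,
\]
be the leading-form map. By (C),
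\begin{equation}\label{eq:leading}
 \ini_1(x_\nu)=\xi_\nu,\qquad \ini_1(y_\nu)=\phi\xi_\nu
 \qquad(0\le\nu\le2).
\end{equation}
We work with the fractional ideal
\[
 M=R+R\phi+\dots+R\phi^m=t^{-m}(x_0,y_0)^m .
\]

\begin{lemma}[Leading forms]\label{lem:leading}
We have $t^{2c-2}B\subset M$, and $\ini_i(M\cap t^iB)=N_i$ for all
$i\in\mathbb Z$.
\end{lemma}
\begin{proof}
Let $M'\subset B$ be the sum of $t^{2c-2}B$ and the $k$-span of the
elements
\begin{equation}\label{eq:monomials}
 t^i\phi^l\xi_1^a\xi_2^b,\qquad
 0\le i\le2c-3,\quad 0\le l\le m+i,\quad 0\le a,b<c,\quad a+b\le i .
\end{equation}
For fixed $i$, the leading forms of these elements are a basis of
$N_i$. Hence an element of $M'\cap t^iB$ involves none of the elements
\eqref{eq:monomials} with a smaller power of $t$, and
$\ini_i(M'\cap t^iB)=N_i$ for all $i$. We prove that $M=M'$.

First we check that $M'$ is an $R$-module. Modulo $t^{2c}B$, the
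generators of $\fm$ are $t\xi_\nu$ and $t\phi\xi_\nu$. Multiply an
element \eqref{eq:monomials} by one of these. The product lies in
$t^{2c-2}B$ or is again of the form \eqref{eq:monomials}, unless the
exponent of $\xi_1$ or $\xi_2$ reaches $c$. In that case $i+1\ge c$,
and (C) gives
\[
 t^{i+1}(\xi_1^c-\xi_2)=t^{i+1-c}g_1(x)\in t^{2c}B,\qquad
 t^{i+1}\xi_2^c=t^{i+1-c}g_2(x)\in t^{2c}B .
\]
So we may replace $\xi_1^c$ by $\xi_2$ and $\xi_2^c$ by $0$, and the
product lies in $M'$. Thus $M'$ is stable under $k[x,y]$. Since
$R=k[x,y]+\fm^{2c}$ and $\fm^{2c}\subset t^{2c}B$, it is stable under
$R$. It contains $1,\phi,\dots,\phi^m$, so $M\subset M'$.

Conversely, by \eqref{eq:leading}, the products of
$1,\phi,\dots,\phi^m$ with the monomials of degree $i$ in $x,y$ have
leading forms spanning $N_i$. By induction, $M'\subset M+t^iB$ for
every $i\ge0$. Taking $i=2c-1$ gives $M'=M+tM'$, and Nakayama's lemma
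gives $M'=M$.
\end{proof}

\begin{proposition}[A criterion for rigidity]\label{prop:criterion}
Under \textup{(F)} and \textup{(C)}, the ideal $(x_0,y_0)^m$ of $R$ is
rigid, and its minimal number of generators is $m+1$.
\end{proposition}
\begin{proof}
The ideal is isomorphic to $M$. The map $\ini_0:M\to N_0=V_m$ is
surjective and kills $\fm M$, which gives the number of generators.

\smallskip\noindent
\emph{Step 1: reformulation.}
Since $K$ is an injective $R$-module, there is an exact sequence
\[
 K=\Hom_R(M,K)\longrightarrow\Hom_R(M,K/M)
 \longrightarrow\Ext^1_R(M,M)\longrightarrow0 .
\]
We must show that every $\theta:M\to K/M$ is multiplication by an
element of $K$. Say that $\theta$ has \emph{order at least $i$} if
each $\theta(\phi^l)$, $0\le l\le m$, has a representative in $t^iB$.
As $K=B[1/t]$, this holds for some $i\in\mathbb Z$. If it holds for
$i=2c-2$, then $\theta=0$ by Lemma~\ref{lem:leading}. It is therefore
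enough to prove the following: if $\theta$ has order at least $i$,
where $i\le2c-3$, then subtracting a multiplication map makes the
order at least $i+1$.

\smallskip\noindent
\emph{Step 2: the leading forms of $\theta$.}
Choose representatives $z_l\in t^iB$ of $\theta(\phi^l)$, and put
$\zeta_l=\ini_i(z_l)$. For $0\le l<m$ and $0\le\nu\le2$, condition (C)
and Lemma~\ref{lem:leading} give
\[
 x_\nu\phi^{l+1}-y_\nu\phi^l\in t^{2c}B\subset t^2M .
\]
Apply $\theta$. Every element of $\theta(M)$ has a representative in
$t^iB$, so
\[
 x_\nu z_{l+1}-y_\nu z_l\in M+t^{i+2}B .
\]
The left side lies in $t^{i+1}B$, and hence in
$(M\cap t^{i+1}B)+t^{i+2}B$. Taking $\ini_{i+1}$ and using
\eqref{eq:leading} and Lemma~\ref{lem:leading}, we get
\[
 \xi_\nu(\zeta_{l+1}-\phi\zeta_l)\in N_{i+1}.
\]

\smallskip\noindent
\emph{Step 3: raising the order.}
Proposition~\ref{prop:graded} provides $\zeta\in\Lambda$ with
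$\zeta_l-\phi^l\zeta\in N_i$. Choose $z\in t^iB$ with leading form
$\zeta$, and $w_l\in M\cap t^iB$ with leading form
$\zeta_l-\phi^l\zeta$. Then $z_l-\phi^lz-w_l$ lies in $t^{i+1}B$ and
represents $\theta(\phi^l)-z\phi^l$. So $\theta$ minus multiplication
by $z$ has order at least $i+1$.
\end{proof}

\section{The five equations}\label{sec:equations}

For a form $H(x,y)$ of degree $j$, put
\[
 \overline H=H(1,\xi_1,\xi_2,\phi,\phi\xi_1,\phi\xi_2)\in A[\phi].
\]
If $j\ge2c-2$, every polynomial in $A[\phi]$ of degree at most $j$
arises in this way. Indeed, $\phi^l\xi_1^a\xi_2^b$ is obtained from
$x_0^{j-a-b}x_1^ax_2^b$ by changing $l$ of its factors $x_\nu$ into
$y_\nu$.

\begin{lemma}[A decomposition of $F$]\label{lem:forms}
There are forms $H_1,H_2$ of degree $d$ and a form $H_0$ of degree
$qd-1$ with the following properties.
\begin{enumerate}
\item[\textup{(a)}]
$F=\overline H_2^{\,q}+\phi^{qc}\,\overline H_0
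+\phi^{2qc-1}\,\overline H_1^{\,q}$ in $A[\phi]$.
\item[\textup{(b)}] The coefficient of $y_0^d$ in $H_1$ is $1$.
\item[\textup{(c)}] The values of $\overline H_2$ at $\phi=0$ and at
$\phi=-1$ are units of $A$.
\end{enumerate}
\end{lemma}
\begin{proof}
In the Artinian local ring $A[\phi]/(\phi^{qc})$, the element $F$ is
congruent to $1$ modulo the maximal ideal. Since $q$ is invertible, it
has a $q$-th root. Represent the root by a polynomial $P_2$ of degree
less than $qc$. Its constant term is a unit. If $P_2(-1)$ is not a
unit, add $\phi^d$ to $P_2$. As $d\ge qc$, we still have
$P_2^q\equiv F\pmod{\phi^{qc}}$.

Likewise, $\psi^nF(1/\psi)\in A[\psi]$ has constant term $1$. Modulo
$\psi^{qc}$ it is the $q$-th power of a polynomial $P$ of degree less
than $qc$ with constant term $1$. Then $P_1=\phi^dP(1/\phi)$ is monic
of degree $d$. The polynomial $\phi^{2qc-1}P_1^q$ has degree $n$ and
agrees with $F$ in all degrees greater than $n-qc$.

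Now $\phi^{2qc-1}P_1^q$ is divisible by $\phi^{qc}$, and $P_2^q$ has
degree at most $qd\le n-qc$. So $F-P_2^q-\phi^{2qc-1}P_1^q$ has terms
only in degrees from $qc$ to $n-qc=qc+qd-1$. Write it as
$\phi^{qc}P_0$ with $\deg P_0\le qd-1$. Lifting $P_0,P_1,P_2$ monomial
by monomial, as above, gives the required forms.
\end{proof}

\begin{definition}[The ring]\label{def:ring}
With $H_0,H_1,H_2$ as in Lemma~\ref{lem:forms}, let $(R,\fm)$ be the
quotient of $k[[x_0,x_1,x_2,y_0,y_1,y_2]]$ by the five equations
\begin{equation}\label{eq:equations}
\begin{aligned}
 x_1y_2-x_2y_1&=H_0,\\
 x_2y_0-x_0y_2&=y_1^{c-1}g_1(y)^{q-1},\\
 x_0y_1-x_1y_0&=x_2^{c-1}g_2(x)^{q-1}-y_0^{c-1}g_1(y)^{q-1},\\
 g_1(x)&=H_1,\\
 g_2(y)&=H_2 .
\end{aligned}
\end{equation}
\end{definition}

From now on $R$ denotes this ring. Put
\[
 \mathbf p_1(z)=(0,\,z_1^{c-1},\,-z_0^{c-1}),\qquad
 \mathbf p_2(z)=(0,\,0,\,z_2^{c-1}),
\]
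so that $z\cdot\mathbf p_\nu(z)=g_\nu(z)$. The first three equations
read $x\times y=\mathbf h$, where
\[
 \mathbf h=g_1(y)^{q-1}\mathbf p_1(y)+g_2(x)^{q-1}\mathbf p_2(x)
 +(H_0,0,0).
\]
Taking the scalar product with $x$ and with $y$ gives two identities
in $R$:
\begin{align}
 g_2(x)^q+g_1(y)^{q-1}\,\bigl(x\cdot\mathbf p_1(y)\bigr)+x_0H_0&=0,
 \label{eq:x-identity}\\
 g_1(y)^q+g_2(x)^{q-1}\,\bigl(y\cdot\mathbf p_2(x)\bigr)+y_0H_0&=0 .
 \label{eq:y-identity}
\end{align}

\section{Geometry of the complete intersection}\label{sec:branches}

\subsection{The contact condition}

Let $\mathfrak p$ be a prime of $R$ with $\dim R/\mathfrak p=1$. The
normalization of the complete local domain $R/\mathfrak p$ is a
discrete valuation ring. Let $|\cdot|$ be an associated absolute
value. For a vector, it denotes the maximum over the entries.

\begin{lemma}[Estimate on a branch]\label{lem:estimate}
Put $\rho=\max(|x|,|y|)$, so that $0<\rho<1$. Then $|x_0|=\rho$, and
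\[
 |g_\nu(x)|\le\rho^d,\qquad
 \Bigl|y_\nu-\frac{y_0}{x_0}\,x_\nu\Bigr|\le\rho^d
 \qquad(\nu=1,2).
\]
\end{lemma}
\begin{proof}
Let $\gamma<1$ be the largest of the five numbers
\[
 \rho^d,\quad |g_1(x)|,\quad |g_2(x)|,\quad |g_1(y)|,\quad |g_2(y)| .
\]
Since $q\ge2$ and $qd-1\ge d+c-1$, we have
$|x\times y|=|\mathbf h|\le\gamma\rho^{c-1}$.

\smallskip\noindent
\emph{Step 1: the vectors are nearly proportional.}
Suppose that $|x_\nu|=\rho$ for some $\nu$. Put $\psi=y_\nu/x_\nu$, so
that $|\psi|\le1$. The entries of $x_\nu(y-\psi x)$ are zero or, up to
sign, entries of $x\times y$. Hence
\begin{equation}\label{eq:proportional}
 |y-\psi x|\le\gamma\rho^{c-2}.
\end{equation}
For every form $G(x,y)$ of degree $c$, it follows that
\begin{equation}\label{eq:substitute-y}
 |G(x,y)-G(x,\psi x)|\le\rho^{c-1}\cdot\gamma\rho^{c-2}<\gamma .
\end{equation}
In the same way, if $|y_\nu|=\rho$ and $\psi=x_\nu/y_\nu$, then
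\begin{equation}\label{eq:substitute-x}
 |G(x,y)-G(\psi y,y)|<\gamma .
\end{equation}

\smallskip\noindent
\emph{Step 2: $\gamma=\rho^d$.}
Suppose that $\gamma>\rho^d$. By the last two equations of
\eqref{eq:equations}, $|g_1(x)|$ and $|g_2(y)|$ are less than
$\gamma$.

If $|x|=\rho$, apply \eqref{eq:substitute-y} to $g_1(y)$ and to
$x\cdot\mathbf p_1(y)$. Substituting $\psi x$ for $y$ turns them into
$\psi^cg_1(x)$ and $\psi^{c-1}g_1(x)$, so both have absolute value
less than $\gamma$. Since $|x_0H_0|\le\rho^{qd}<\gamma^q$, identity
\eqref{eq:x-identity} then gives $|g_2(x)|<\gamma$.

If $|y|=\rho$, apply \eqref{eq:substitute-x} to $g_2(x)$ and to
$y\cdot\mathbf p_2(x)$. They turn into $\psi^cg_2(y)$ and
$\psi^{c-1}g_2(y)$, so both have absolute value less than $\gamma$.
Now \eqref{eq:y-identity} gives $|g_1(y)|<\gamma$.

In either case all five numbers are less than $\gamma$, which is
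absurd.

\smallskip\noindent
\emph{Step 3: $|x_0|=\rho$.}
For $z=x$ and for $z=y$, Step~2 gives
$|g_1(z)|,|g_2(z)|\le\rho^d<\rho^c$. The bound on $g_2$ forces
$|z_2|<\rho$, and then the bound on $g_1$ forces $|z_1|<\rho$.

Suppose that $|x_0|<\rho$. Then $y_0$ is the only variable of absolute
value $\rho$, so $|H_1|=\rho^d$ by Lemma~\ref{lem:forms}(b). On the
other hand, $\psi=x_0/y_0$ has $|\psi|<1$, and
\eqref{eq:substitute-x} gives $|g_1(x)-\psi^cg_1(y)|<\rho^d$. Thus
$|g_1(x)|<\rho^d$, contradicting $g_1(x)=H_1$.

So $|x_0|=\rho$. The two inequalities of the lemma now follow from
Step~2 and from \eqref{eq:proportional} with $\psi=y_0/x_0$.
\end{proof}

\begin{proposition}\label{prop:contact}
The ring $R$ is a complete intersection of dimension one, and $t=x_0$
is a nonzerodivisor. The elements $\phi,\xi_1,\xi_2$ of
\eqref{eq:coordinates} and
\[
 \eta_\nu=\frac{y_\nu-\phi x_\nu}{t^d},\qquad
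 u_\nu=\frac{g_\nu(x)}{t^d}\qquad(\nu=1,2)
\]
of $R[1/t]$ are integral over $R$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:estimate}, $t$ lies in no prime $\mathfrak p$ with
$\dim R/\mathfrak p=1$. So $R/tR$ is Artinian. The five equations and
$t$ are therefore a system of parameters of a six-dimensional regular
local ring, and hence a regular sequence. This proves the first
assertion.

Lemma~\ref{lem:estimate} now applies to each minimal prime
$\mathfrak p$ of $R$, and shows that the seven elements are integral
over $R/\mathfrak p$. Fix one of them, and multiply together monic
polynomials over $R$ that it satisfies modulo the minimal primes. The
value of the product is nilpotent, so a power of the product is an
equation of integral dependence.
\end{proof}

Define
\[
 B=R[\phi,\xi_1,\xi_2,\eta_1,\eta_2,u_1,u_2]\subset R[1/t].
\]
This ring is finite over $R$, and $\fm B=tB$. It satisfies (C) because
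$d\ge2c$.

\subsection{The fibre condition and irreducibility}

\begin{proposition}\label{prop:fibre}
The ring $B$ satisfies \textup{(F)} and is a domain. Its fraction
field is a totally ramified extension of $k((t))$ of degree $e$.
\end{proposition}
\begin{proof}
\emph{Step 1: seven relations.}
In this step, each $*$ stands for some polynomial over $k$ in
$t,\phi,\xi_1,\xi_2,\eta_1,\eta_2,u_1,u_2$. In $B$ we have
\[
 x=t\,(1,\xi_1,\xi_2),\qquad y=\phi x+t^d(0,\eta_1,\eta_2),\qquad
 g_\nu(x)=t^du_\nu .
\]
Expanding, we find
\[
\begin{gathered}
 g_\nu(y)=t^d(\phi^cu_\nu+t*),\qquad
 x\cdot\mathbf p_1(y)=t^d(\phi^{c-1}u_1+t*),\\
 H_j=t^{\deg H_j}(\overline H_j+t*),
\end{gathered}
\]
where $\overline H_j$ is read as the polynomial
$H_j(1,\xi_1,\xi_2,\phi,\phi\xi_1,\phi\xi_2)$. In particular, the right
sides of the second and third equations of \eqref{eq:equations} have
the form $t^{d+c-1}*$. Their left sides are $-t^{d+1}\eta_2$ and
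$t^{d+1}\eta_1$.

Cancel powers of $t$ in the definitions of $u_1,u_2$, in the last four
equations of \eqref{eq:equations}, and in \eqref{eq:x-identity}. This
gives the relations
\begin{equation}\label{eq:relations}
\begin{gathered}
 \xi_1^c-\xi_2=t^{d-c}u_1,\qquad \xi_2^c=t^{d-c}u_2,\qquad
 \eta_1=t*,\qquad \eta_2=t*,\\
 u_1=\overline H_1+t*,\qquad \phi^cu_2=\overline H_2+t*,\qquad
 u_2^q+\phi^{qc-1}u_1^q+\overline H_0=t* .
\end{gathered}
\end{equation}
Let $T$ be the polynomial ring over $k$ in the eight letters, let
$J\subset T$ be generated by these seven relations, and let $B'$ be the
$t$-adic completion of $T/J$. We study $B'$ first, and then identify
it with $B$.

\smallskip\noindent
\emph{Step 2: the fibre of $B'$.}
Setting $t=0$ and eliminating $\eta_1,\eta_2,u_1$ gives
\[
 B'/tB'=A[\phi,u_2]\big/\bigl(\phi^cu_2-\overline H_2,\ \
 u_2^q+\phi^{qc-1}\overline H_1^{\,q}+\overline H_0\bigr).
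\]
The constant term of $\overline H_2$ is a unit, so the first relation
makes $\phi$ invertible, and $u_2=\phi^{-c}\overline H_2$. Multiplied
by $\phi^{qc}$, the second relation becomes $F=0$, by
Lemma~\ref{lem:forms}(a). Therefore
\[
 B'/tB'=A[\phi,\phi^{-1}]/(F)=\Lambda .
\]
It follows that $(J,t)$ is primary to a maximal ideal $\mathfrak n$ of
$T$, and that $B'=\widehat T_{\mathfrak n}/J\widehat T_{\mathfrak n}$.
The seven relations and $t$ are a system of parameters of the
eight-dimensional regular local ring $\widehat T_{\mathfrak n}$. So
$B'$ is local of dimension one, $t$ is a nonzerodivisor on it, and it
is free of rank $e$ over $k[[t]]$.

\smallskip\noindent
\emph{Step 3: $B'$ is a domain.}
Let $L$ be a residue field of the $e$-dimensional $k((t))$-algebra
$B'[1/t]$, and let $v$ be the valuation of $L$ with $v(t)=1$. It is
nonnegative on $B'$. By Lemma~\ref{lem:forms}(c), $\overline H_2$ is a
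unit of $\Lambda$, so $u_2$ is a unit of $B'$. The first two relations
in \eqref{eq:relations} now give
\[
 v(\xi_2)=\frac{d-c}{c},\qquad v(\xi_1)=\frac{d-c}{c^2}<1 .
\]
Since $F=0$ in $\Lambda$, we have
\[
 (1+\phi)^n+\xi_1\sum_{i=0}^{n-1}(\xi_1\phi)^i\in tB' ,
\]
and the sum has valuation zero. Hence $n\,v(1+\phi)=v(\xi_1)$, that is,
\[
 v(1+\phi)=\frac{d-c}{e}.
\]
By \eqref{eq:numerical} this fraction is in lowest terms. So the
ramification index of $L$ over $k((t))$ is at least $e$. As
$[L:k((t))]\le e$, the extension is totally ramified of degree $e$, and
$B'[1/t]=L$. Thus $B'\subset B'[1/t]$ is a domain.

\smallskip\noindent
\emph{Step 4: $B'=B$.}
Being finite over $R$, the ring $B$ is $t$-adically complete. So the
map $T/J\to B$ of Step~1 extends to $B'\to B$. Because $R=k+\fm$ and
$\fm\subset tB$, this map is surjective modulo $t$, and hence
surjective. Every nonzero ideal of the one-dimensional local domain
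$B'$ contains a power of $t$, and $t$ is not nilpotent in $B$. The
kernel is therefore zero.
\end{proof}

\section{The counterexamples}\label{sec:counterexamples}

The following implication is standard; compare
\cite[Proposition~4.3]{HIW19}. We include the short argument.

\begin{lemma}\label{lem:tensor}
Let $D$ be a one-dimensional Gorenstein local domain and $M$ a
finitely generated, torsion-free, rigid $D$-module. Then
$M\otimes_DM^*$ is torsion-free.
\end{lemma}
\begin{proof}
The module $M$ is maximal Cohen--Macaulay, so
$\RHom_D(M^*,D)\simeq M$ \cite[Theorem~3.3.10]{BH98}. By adjunction,
\[
 \RHom_D(M\otimes^{\mathbf L}_DM^*,D)\simeq\RHom_D(M,M).
\]
The edge map of the associated spectral sequence embeds
$\Ext^1_D(M\otimes_DM^*,D)$ in $\Ext^1_D(M,M)=0$. By local duality, the
torsion submodule of $M\otimes_DM^*$ is the Matlis dual of the former
group, so it vanishes.
\end{proof}

\begin{theorem}\label{thm:main}
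The ring $R$ of Definition~\ref{def:ring} is a complete intersection
domain of dimension one, embedding dimension six and multiplicity $e$.
Its normalization has residue field $k$. The ideal $I=(x_0,y_0)^m$ is
rigid and needs $m+1$ generators, and $I\otimes_RI^*$ is torsion-free.
\end{theorem}
\begin{proof}
By Proposition~\ref{prop:contact}, $R$ is a one-dimensional complete
intersection. Its equations have no linear terms, so its embedding
dimension is six. Proposition~\ref{prop:fibre} shows that
$R\subset B$ is a domain whose fraction field is totally ramified over
$k((t))$, which gives the assertion on the normalization. Since $B$ is
finite and birational over $R$ with $\fm B=tB$, the multiplicity of
$R$ is $\dim_kB/tB=e$.

The extension $R\subset B$ satisfies (F) and (C). The statements about
$I$ follow from Proposition~\ref{prop:criterion} and
Lemma~\ref{lem:tensor}.
\end{proof}

\begin{theorem}\label{thm:all}
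Let $s\ge5$ and $r\ge1$. Choose distinct primes $p_1,\dots,p_{s-5}$
not dividing $2e$, and put
\[
 R'=R[w_1,\dots,w_{s-5}]/(w_j^{p_j}-t^2)_{j},\qquad
 R''=R'[[z_1,\dots,z_{r-1}]] .
\]
Then $R''$ is a complete local complete intersection domain of
codimension $s$ and dimension $r$. The ideal $I''=IR''$ is rigid and
not principal, and $I''$ and $I''\otimes_{R''}(I'')^*$ are maximal
Cohen--Macaulay.
\end{theorem}
\begin{proof}
The ring $R'$ is complete local, and free of rank $p_1\cdots p_{s-5}$
over $R$. Let $K$ be the fraction field of $R$. With $v(t)=1$, its
value group is $\frac1e\mathbb Z$. In any residue field of
$R'\otimes_RK$ we have $v(w_j)=2/p_j$, so the ramification index over
$K$ is divisible by every $p_j$. Thus $R'\otimes_RK$ is a field, and
$R'$ and $R''$ are domains.

The ring $R''$ has dimension $r$, and it is defined by $s$ equations
without linear terms in $r+s$ variables. So it is a complete
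intersection of codimension $s$.

The map $R\to R''$ is flat and local. Hence $I''=I\otimes_RR''$ still
needs $m+1$ generators, and flat base change gives
\[
 \Ext^1_{R''}(I'',I'')=0,\qquad
 I''\otimes_{R''}(I'')^*=(I\otimes_RI^*)\otimes_RR'' .
\]
The element $t$ is regular on $I$ and on $I\otimes_RI^*$. So
$t,z_1,\dots,z_{r-1}$ is a regular sequence on the extension of each
to $R''$, and both extensions have depth $r$.
\end{proof}

\end{document}
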